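\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Delocalization of Quantum Walks in Random Environments\\ in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a coined quantum walk on $\Z^d$ whose transition amplitudes carry independent, uniformly distributed phases, frozen in time. Such walks are known to localize when $d=1$, and in every dimension when the coin is close to a trapping permutation.

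We prove that for every $d\ge3$ there is a non-empty open set of coins in $U(2d)$ for which the spectrum is almost surely purely absolutely continuous and fills the unit circle. The model therefore has an Anderson transition. In the same regime the averaged motion is at least diffusive: the moment of order $p$ of the position is at least $T^{p/2-o(1)}$ at time scale $T$. Both results also hold for Fourier, Hadamard and Haar distributed coins of large fixed size.
\end{abstract}

\section{Introduction}

A coined quantum walk alternates a unitary rotation of an internal state, the coin, with a lattice shift whose direction is read off that state. Joye and Merkli \cite{JM} compared two ways of putting random phases into the coin of a walk on $\Z$. If the phases are drawn afresh at each time step, the averaged motion is diffusive. If they are attached to the lattice and frozen, the walker is dynamically localized. Other coin distributions on $\Z$ were treated in \cite{ASW}. Joye \cite{J} extended the frozen model to $\Z^d$ and proved dynamical localization for coins close to a permutation that traps the walker. Related strong disorder results are in \cite{HJS,ABJ1,JSW}.

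This leaves the question whether a frozen environment can let the walker through. On trees it can: Hamza and Joye \cite{HJ} found open sets of coins with either spectral type, their proof of delocalization being a path count specific to trees. On lattices, absolutely continuous spectrum has been derived from a non-zero flux index, as for interface currents \cite{ABJ2}. The walks of \cite{J} carry no net flux, and to our knowledge no open set of coins with continuous spectrum was known for them. For the self-adjoint Anderson model on $\Z^d$, $d\ge3$, a recent preprint of OpenAI \cite{O} obtains purely absolutely continuous spectrum on a short energy interval at weak disorder. It leaves diffusion open.

\medskip
We show that for $d\ge3$ the model of \cite{JM,J} has a delocalized phase. The phases are uniform on the circle, so the operator is not a small perturbation of a periodic one, and no time reversal symmetry is assumed. The result covers the whole spectrum and comes with a lower bound on transport having the diffusive exponent.

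We regard a site whose phase has not been revealed as an open lead, and follow the scattering matrix between the leads as they become sparser. The squared moduli of its entries define a Markov chain. Revealing one phase has exactly the effect, in expectation, of eliminating one state of this chain. For $d\ge3$ we show that the fluctuations around this classical elimination are summable over all scales.

\medskip
Several features of this strategy appear first in \cite{O}. They are the Laplacian built from squared moduli, the revelation of the disorder in random order, a bound preventing rows from concentrating, and the exposure of a few exterior sites before an exceptional region is completed. We use no result of \cite{O}. Here the exact elimination identity replaces its self-consistent equation, and Sobolev and isoperimetric inequalities replace its two-sided comparison with a fixed Laplacian. This allows for non-reversible chains. The matrix martingale of Section \ref{s:thin} follows the analysis of randomized Gaussian elimination in \cite{KS,CK}. The treatment of bad boxes and of resolvent decay comes from multiscale analysis \cite{FS,DK}, and the passage to pure absolute continuity is in the spirit of \cite{JL,O}.

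\section{Setup and Main Results}

Let $d\ge3$ and let $N$ be a multiple of $2d$. To each coin state $\tau\in\{1,\dots,N\}$ we assign a unit vector $v(\tau)\in\Z^d$, each of the $2d$ unit vectors being used equally often. The Hilbert space is $\mathbb C^N\otimes l^2(\Z^d)=l^2(\cX)$, where $\cX=\{1,\dots,N\}\times\Z^d$. Elements $x=(\tau,u)$ of $\cX$ are called \emph{sites}, and elements of $\Z^d$ \emph{points}. We write $|x-y|$ for the sup-distance between positions, and $\Lambda(u,R)$ for the set of sites, or points, within distance $R$ of $u$.

Given coins $\mathsf C_u\in U(N)$, one step of the walk is
\begin{equation}
U_\omega=aS,\qquad S|\tau,u\ra=\sum_{\tau'}(\mathsf C_u)_{\tau'\tau}\,|\tau',u+v(\tau')\ra,\qquad a|x\ra=a_x|x\ra .
\end{equation}
The phases $a_x=e^{i\omega_x}$ are i.i.d., uniform on the circle and independent of the coins. For $N=2d$ and a constant coin this is the model of \cite{J}, which is that of \cite{JM} when $d=1$. With $X$ the position operator, we set $\la|X|^p\ra_\Psi(n)=\||X|^{p/2}U_\omega^n\Psi\|^2$.

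\medskip\noindent
{\bf Assumptions:} We consider three families of coins.

\noindent{\bf (a)} $N=2d$, and the coin is constant and belongs to a set $\mathcal O\subset U(2d)$.

\noindent{\bf (b)} $N\ge N_0$, and the coin is constant. The matrix $(|\mathsf C_{\tau'\tau}|^2)$ has entries at most $N^{-g}$ and second singular value at most $1-g$.

\noindent{\bf (c)} $N\ge N_0$, and the coins are i.i.d.\ and Haar distributed on $U(N)$.

\medskip
Family (b) contains the Fourier coin and all complex Hadamard coins of size $N\ge N_0$.

\medskip\noindent{\bf Main result.}
\begin{thm}[Spectrum]\label{main}
Let $d\ge3$ and $g\in(0,1)$. There are a non-empty open set $\mathcal O\subset U(2d)$ and a number $N_0$ such that the following holds almost surely under any one of {\rm(a), (b), (c)}. The spectral measure of every basis vector $|x\ra$ is equivalent to Lebesgue measure on the unit circle. In particular, the spectrum of $U_\omega$ is the unit circle and is purely absolutely continuous.
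\end{thm}

The main theorem of \cite{J} gives almost surely pure point spectrum, and $\sup_n\la|X|^p\ra_\Psi(n)<\infty$ for finitely supported $\Psi$, for all coins near the permutation that exchanges opposite directions. Hence:

\begin{cor}[Anderson transition]
For every $d\ge3$, $U(2d)$ contains a non-empty open set of coins for which $U_\omega$ is almost surely pure point and dynamically localized, and another for which it is almost surely purely absolutely continuous.
\end{cor}

\noindent{\bf Remarks:}\\
1) The set $\mathcal O$ is described in the appendix. It accumulates at the identity and is a neighbourhood of certain coins that decouple positive from negative directions. Its generic element has no zero entry, so that the walker can return along every closed path. For $d=1$ every coin without zero entries is localizing \cite{JM}.\\
2) By the Riemann--Lebesgue lemma, almost surely $\la|X|^p\ra_\Psi(n)\to\infty$ for all $p>0$ and $\Psi\ne0$.

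\medskip
General arguments turn absolute continuity into a lower bound $T^{p/d}$ on the time averaged moments. We obtain the exponent found in \cite{JM} for temporal disorder.

\begin{thm}[Transport]\label{transport}
In the setting of Theorem \ref{main}, for all $p,\eps>0$ and all sufficiently large $T$,
\[
M_p(T):=\frac1T\sum_{n\ge0}e^{-n/T}\sum_\tau\E\,\la|X|^p\ra_{|\tau,0\ra}(n)\ \ge\ T^{p/2-\eps}.
\]
\end{thm}

\noindent{\bf Remark:} We do not prove a matching upper bound, and we do not locate the transition. The uniformity of the phases is used throughout.

\subsection{Closing sites}

In this subsection $S$ is any contraction on the $l^2$ space of a set of sites, with finitely many non-zero entries in each row and column. For a finite set $B$ put $a_B=a1_B$ and
\[
H(B)=H_S(B)=(1-Sa_B)^{-1}S=S(1-a_BS)^{-1}.
\]
Almost surely these inverses exist for all finite $B$, since $\det(1-Sa_B)$ is a non-zero polynomial in the phases. The compression of $H(B)$ to $B^c$ is denoted by $S^B$. We say that it arises by \emph{closing} $B$, and call the other sites \emph{open}.

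If $\varphi$ is supported in $B^c$, then $\psi=H(B)\varphi$ solves $\psi=S(\varphi+a_B\psi)$. This equation and its transpose show that $S^B$ is a contraction, and is unitary if $S$ is. For disjoint $B,B'$ and a second contraction $W$,
\begin{gather}
H(B\cup B')-H(B)=H(B)a_{B'}H(B\cup B')=H(B\cup B')a_{B'}H(B),\label{res1}\\
H_W(B)-H_S(B)=(1-Wa_B)^{-1}(W-S)(1-a_BS)^{-1}.\label{res2}
\end{gather}
By (\ref{res1}), $(S^B)^{B'}=S^{B\cup B'}$, so sites may be closed in any order.

For unitary $S$ the matrix $P_{xy}=|S_{xy}|^2$ is doubly stochastic. For real finitely supported $f$ let
\begin{equation}\label{form}
Q_S(f)=\|f\|_2^2-\la f,Pf\ra=\tfrac12\sum_{x,y}P_{xy}(f_x-f_y)^2=\tfrac12\|[S,f]\|_{\rm HS}^2 .
\end{equation}
Functions in $\R^V$ are always extended by zero outside $V$.

\begin{lem}\label{one}
Let $S$ be unitary, $|S_{jj}|\le1/2$ and $S'=S^{\{j\}}$. Then $S'_{xy}=S_{xy}+\alpha S_{xj}S_{jy}$, where $|\alpha|\le2$ and $\E\alpha=0$. There is a real symmetric matrix $\Delta$ with $\E\Delta=0$ such that, for functions $f,g$ of the sites other than $j$,
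\[
Q_{S'}(f)\ge\min_{f_j}Q_S(f)-\la f,\Delta f\ra,\qquad |\la g,\Delta f\ra|\le8\,\Gamma_j(g)^{1/2}\Gamma_j(f)^{1/2}.
\]
Here $\Gamma_j(f)=\min_{c\in\R}\sum_{x\ne j}(P_{xj}+P_{jx})(f_x-c)^2$.
\end{lem}

\begin{proof}
We have $\alpha=a_j/(1-a_jS_{jj})$, so $\E\alpha=0$ and $\E|\alpha|^2=1/t$ with $t=1-P_{jj}$. Thus
\[
|S'_{xy}|^2=P_{xy}+P_{xj}P_{jy}/t+D_{xy},\qquad D_{xy}=2\Re(\alpha\overline{S_{xy}}S_{xj}S_{jy})+(|\alpha|^2-1/t)P_{xj}P_{jy}.
\]
Let $\Delta$ be the symmetric part of $D$. With $s_1=\sum_{x\neq j}f_xP_{xj}$ and $s_2=\sum_{y\neq j}P_{jy}f_y$,
\[
Q_{S'}(f)+\la f,Df\ra-\min_{f_j}Q_S(f)=\frac{(s_1+s_2)^2}{4t}-\frac{s_1s_2}{t}\ge0 .
\]
Since $\|\overline S\|=1$, we have $|\la g,Df\ra|\le8(\sum_{x\ne j}P_{xj}g_x^2)^{1/2}(\sum_{y\ne j}P_{jy}f_y^2)^{1/2}$. Both $|S'_{xy}|^2$ and its mean are doubly stochastic, so the rows and columns of $D$ sum to zero. We may therefore subtract constants from $f$ and $g$ in this bound.
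\end{proof}

\subsection{A finite volume criterion}

We return to the walk and tile $\Z^d$ by cubes of side $s$. Let $A_0$ be the set of sites $(\tau,u)$ such that $u$ and $u-v(\tau)$ lie in different cubes. Such a site is an entrance of the first cube and an exit of the second, and we call it a \emph{port} of both. Closing the sites of a cube that are not in $A_0$ gives a unitary \emph{cube matrix} from its entrances to its exits.

Suppose the coin states are partitioned into \emph{classes} with two properties. Each class contains the same number of states moving along each coordinate axis. Also, in the graph on $\cX$ that joins $x$ and $y$ when $S_{xy}\neq0$ or $S_{yx}\neq0$, the sites of each class almost surely lie in one component. All $2d$ faces of a cube then carry equally many ports of a given class.

\medskip\noindent{\bf Condition C$(h,\ell)$.} We have $Ns^d\le\ell$. With probability at least $1-e^{-(\log\ell)^2}$, the squared moduli $P_{xy}$ of the cube matrix are at most $(\log\ell)^{-5200}$, and every partition $\Omega\cup\Omega'$ of the ports of one class satisfies
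\begin{equation}\label{cut}
\sum_{x\in\Omega,\,y\in\Omega'}(P_{xy}+P_{yx})\ge h\min(|\Omega|,|\Omega'|)^{2/3}.
\end{equation}

\begin{prop}\label{crit}
For $d\ge3$ and $h>0$ there is $\ell_*(d,h)$ such that Condition {\rm C}$(h,\ell_0)$, for a single integer $\ell_0\ge\ell_*$, implies the conclusions of Theorems \ref{main} and \ref{transport}.
\end{prop}

The proposition is proved in Sections \ref{s:proofs} and \ref{s:tr}. The condition is verified for (a), (b) and (c) in the appendix.

\section{Proofs}\label{s:proofs}

\subsection{A priori estimates}

A random subset $B$ of a fixed finite set $\Lambda$ is \emph{admissible} if $\E F(a_B)=F(0)$ for every holomorphic polynomial $F$, conditionally on the coins. Sets independent of the phases are admissible. Suppose that $B\cap B'=\emptyset$ and that, given the coins and $(B,a_B,B')$, the phases on $B'$ are i.i.d.\ uniform. Then $B\cup B'$ is admissible if and only if $B$ is. The next lemma extends the usual fractional moment bound \cite{AM,HJS} to such sets.

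\begin{lem}\label{weg}
For a contraction $S$, an admissible $B\subset\Lambda$, unit vectors $\varphi,\varphi'$ and any site $x$,
\[
\E|\la\varphi,(1-Sa_B)^{-1}\varphi'\ra|^{1/2}\le C,\qquad \E\|H(B)\|^{1/2}\le C|\Lambda|^2,\qquad \E\sum_{y\notin B}|H(B)_{xy}|^2\le1 .
\]
\end{lem}

\begin{proof}
For $t<1$ let $G=(1-tSa_B)^{-1}$. The function $w=\la\varphi,G\varphi\ra$ is holomorphic in $a_B$ and has positive real part. Hence $\E|w|^{1/2}\le\sqrt2\,\Re\E w^{1/2}=\sqrt2$. Polarization and Fatou's lemma give the first bound. The second follows from $H=S+Sa_BS+Sa_BHa_BS$. For the third, note that
\[
G+G^*-1=G(1-t^2S1_BS^*)G^*\ge GS1_{B^c}S^*G^*,
\]
and that the diagonal entries on the left have mean one.
\end{proof}

A \emph{$\xi$-chain} is a sequence of sites with consecutive distances at most $\xi$.

\begin{lem}\label{range}
Let $L$ be large. Let $T$ be a contraction on at most $e^L$ sites, with $|T_{x'y'}|\le e^{-L^3}$ for $|x'-y'|>\xi$. Let $B$ be a random set independent of the phases. Suppose that, for every $\xi$-chain from $x$ to $y$, the probability that $B$ contains all its intermediate sites is at most $e^{-L^3}$. Then $\P(|H_T(B)_{xy}|>e^{-L^2})\le e^{-L^2}$.
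\end{lem}

\begin{proof}
Put $\epsilon=e^{-L^3/4}$. Delete the entries of $T$ at distance greater than $\xi$ and multiply by $1-\epsilon$. The resulting $T'$ satisfies $\|T-T'\|\le2\epsilon$ and $\|T'\|\le1-\epsilon/2$. On the polydisc, $((1-T'a)^{-1}T')_{xy}=\sum_\nu c_\nu a^\nu$ is bounded by $2/\epsilon$. If $c_\nu\neq0$, the support of $\nu$ is the set of intermediate sites of a $\xi$-chain from $x$ to $y$. By orthogonality of monomials,
\[
\E|H_{T'}(B)_{xy}|^2=\sum_\nu|c_\nu|^2\,\P(\operatorname{supp}\nu\subset B)\le4\epsilon^2 .
\]
By (\ref{res2}) and Lemma \ref{weg}, $\|H_T(B)-H_{T'}(B)\|\le8\epsilon^{1/2}$ outside an event of probability $Ce^{2L}\epsilon^{1/8}$.
\end{proof}

We use two standard tools. The first is that, for $n\ge3$,
\begin{equation}\label{sob}
Q_S(1_\Omega)\ge h|\Omega|^{1-1/n}\ \ \forall\,\Omega\subset V\quad\Longrightarrow\quad\|f\|_{2n/(n-2)}^2\le Ch^{-2}Q_S(f)\ \ \forall f\in\R^V.
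\end{equation}
Indeed, integrating over level sets gives $2h\|g\|_{n/(n-1)}\le\sum P_{xy}|g_x-g_y|$ for $g\ge0$. One then takes $g=|f|^{2(n-1)/(n-2)}$ and applies Cauchy--Schwarz.

The second is the matrix Freedman inequality \cite{T}. Let $Y_i$ be $n_1\times n_2$ martingale differences of norm at most $b$. Suppose that the sums of the conditional expectations of $Y_iY_i^*$ and of $Y_i^*Y_i$ have norm at most $v$. Then
\begin{equation}\label{freed}
\P\Big(\max_k\Big\|\sum_{i\le k}Y_i\Big\|\ge t\Big)\le(n_1+n_2)\exp\Big(-\frac{t^2}{2v+2bt/3}\Big).
\end{equation}

\subsection{Thinning the open sites}\label{s:thin}

\begin{prop}\label{thin}
There is an absolute constant $\eta\in(0,1/10]$ such that the following holds for $\sigma,\xi\ge1$ and $L\ge L_0(\sigma)$. Let $S$ be unitary, and let $V$ have cardinality and diameter at most $e^L$. Suppose that, for $x\ne y$ in $V$ and $f\in\R^V$,
\[
|S_{xx}|\le\eta,\qquad |S_{xy}|^2\le L^{-2560},\qquad |S_{xy}|\le e^{-L^3}\text{ if }|x-y|>\xi,\qquad\|f\|_8^2\le\sigma Q_S(f).
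\]
Fix $A\subset V$ and put $S'=S^{V\sm A}$. With probability at least $1-e^{-L}$, for all $x\ne y$ in $A$ and $f\in\R^A$,
\begin{gather*}
|S'_{xx}-S_{xx}|\le1/L,\qquad |S'_{xy}|^2\le\epsilon(|x-y|),\quad\text{where }\ \epsilon(\rho)=L^{-80}\min(1,\xi L^4/\rho)^{1/16},\\
(1+1/L)\,Q_{S'}(f)\ge\min\{Q_S(g):g\in\R^V,\ g|_A=f\}.
\end{gather*}
\end{prop}

\begin{proof}
Close the sites of $V\sm A$ in uniformly random order. After $i$ steps let $S^{(i)}$ be the current matrix, $M_i$ the set still to be closed, $V_i=A\cup M_i$, and $Q_i$ the form of $S^{(i)}$ on $\R^{V_i}$. Put
\[
m_i=|M_i|,\qquad\theta_i=m_i/m_0,\qquad\lambda_i=L^{-160}\theta_i^{1/16},\qquad\psi_i(z)=|z|^4/(|z|^2+\lambda_i).
\]
Define forms on $\R^V$ by $\widehat Q_0=Q_0$ and $\widehat Q_{i+1}=\widehat Q_i+Q_{i+1}-\min_{f_j}Q_i$, where $j$ is the site being closed and $Q_i$ acts on the restriction to $V_i$. By induction, $Q_i$ is the minimum of $\widehat Q_i$ over the closed coordinates.

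Let $G=Q_0^{-1}$, whose entries are non-negative. By duality, $\|G\|_{8/7\to8}\le\sigma$. Let $p$ be the off-diagonal part of column $y$ of $(P+P^T)/2$ on $V$. Then $(1-P_{yy})G|y\ra=|y\ra+Gp$ and $\|p\|_{8/7}\le L^{-320}$. Hence
\begin{equation}\label{green}
G_{yy}\le1+\eta,\qquad\Big(\sum_{x\ne y}G_{xy}^8\Big)^{1/8}\le2\sigma L^{-320}.
\end{equation}

We stop the process at the first $i$ for which one of the following fails, with $x\ne y$ in $V_i$:
\begin{enumerate}
\item[(I1)] $\sum_{z\in M_i\sm\{y\}}G_{zy}1\{G_{zy}>\lambda_i^2\}\le\eta$;
\item[(I2)] $(1+1/L)\widehat Q_i\ge Q_0$;
\item[(I3)] $\Phi_y:=\sum_{z\in M_i\sm\{y\}}\psi_i(S^{(i)}_{zy})\le L^{-10}$, and likewise for the transpose of $S^{(i)}$;
\item[(I4)] $|S^{(i)}_{xy}|^2\le\epsilon(|x-y|)$ and $|S^{(i)}_{yy}-S_{yy}|\le1/L$.
\end{enumerate}
It suffices to show that, with the stated probability, all four hold up to and including this stopping time. Each exceptional event below has probability $O(e^{-L^2})$, and there are $O(e^{3L})$ of them.

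We say that a martingale has \emph{size} $b$ if its increments have norm $O(b)$ and conditional second moments of norm $O(b^2/m_i)$. Since $\sum1/m_i\le2L$, (\ref{freed}) bounds such a martingale by $O(L^3b)$ outside an exceptional event. Quantities attached to a site are frozen when that site is closed. We drop the index $i$ where possible, so that $S,P$ refer to the current step.

\medskip
\emph{Proof of (I1).} By (\ref{green}), each term of the sum is $O(L^{-320})$. Its mean is at most $\theta(2\sigma)^8L^{-2560}\lambda^{-14}=O(L^{-320})$. Exponential moments for sampling without replacement are at most those for sampling with replacement \cite{Ho}. So $L^3$ times the sum has exponential moment at most $2$, and Markov's inequality applies.

\medskip
\emph{Proof of (I2).} Choosing $c=f_j$ in $\Gamma_j$ gives $\sum_{j\in M}\Gamma_j\le4Q_i\le4\widehat Q$. Choosing $c=0$ and using H\"older's inequality, (I4) and (I2) gives
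\[
\Gamma_j(f)\le2L^{-20}\|f\|_8^2\le\beta\widehat Q(f),\qquad\beta=4\sigma L^{-20}.
\]
Let $\Delta_j$ be the matrix of Lemma \ref{one}, restricted to $V_{i+1}$, and put $E_j=\widehat Q^{-1/2}\Delta_j\widehat Q^{-1/2}$. That lemma gives $\Delta_j\widehat Q^{-1}\Delta_j\le64\beta\Gamma_j$. Therefore $\|E_j\|\le8\beta$ and $\sum_jE_j^2\le256\beta$.

Put $Y=Q_0^{1/2}\widehat Q_i^{-1/2}$, so that $\|Y\|^2\le2$. Since $\widehat Q_{i+1}\ge\widehat Q_i-\Delta_j$,
\[
Q_0^{1/2}\big(\widehat Q_{i+1}^{-1}-\widehat Q_i^{-1}\big)Q_0^{1/2}\le Y(E_j+2E_j^2)Y^* .
\]
The right side has conditional mean $O(\beta/m)$, and its centred part defines a martingale of size $\sqrt\beta$. Hence $Q_0^{1/2}\widehat Q_i^{-1}Q_0^{1/2}\le1+O(L^{-7})$, which gives (I2).

We record a consequence of (I2). For $g\in\R^{V_i}$ and any extension $\tilde g$ to $V$, Cauchy--Schwarz gives $\|g\|_2^4\le\la g,Gg\ra Q_0(\tilde g)$. Using $s^2/t\ge2s-t$ we get $Q_i(g)\ge2\|g\|_2^2-(1+1/L)\la g,Gg\ra$, that is,
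\begin{equation}\label{PG}
\la g,Pg\ra\le(1+1/L)\la g,Gg\ra-\|g\|_2^2 .
\end{equation}
Together with (\ref{green}), (I1) and the Schur test, this yields
\begin{equation}\label{sse}
\la g,Pg\ra\le3\eta\|g\|_2^2+2\lambda^2\|g\|_1^2,\qquad g\in\R^{M}.
\end{equation}

\medskip
\emph{Proof of (I3).} Write $g(p)=p/(p+\lambda)$, an increasing subadditive function. For $p=|z|^2$ we have
\[
\psi(z)=pg(p),\qquad p=\lambda g(p)+\psi(z),\qquad|\nabla\psi|\le4|z|,\qquad\|\nabla^2\psi\|\le Cg(p).
\]
For $p,p'\in[0,1]$ we also have $g(pp')\le3g(p)g(p')$ and $p'g(p)\le pg(p)+p'g(p')$.

Fix $y$, and put $p_x=P_{xy}$ and $g_x=g(p_x)$ for $x\in M\sm\{y\}$. Close $j\ne y$, keeping $\lambda$ fixed for the moment. By Taylor's formula, $\Phi_y$ changes by
\begin{equation}\label{incr}
-p_jg_j+\Re\Big(\alpha S_{jy}\sum_{x\ne j}\zeta_xS_{xj}\Big)+\mathcal R_j,\qquad|\mathcal R_j|\le Cp_j\sum_{x\ne j}P_{xj}\big(g_x+g(P_{xj})g_j\big).
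\end{equation}
Here $x$ runs over $M\sm\{y\}$, and $\zeta$ is independent of $j$ with $\|\zeta\|_2\le4$. In the part containing $g_x$, substitute $p_j=\lambda g_j+p_jg_j$. By (I3) we obtain
\[
\sum_j|\mathcal R_j|\le C\lambda\la g,Pg\ra+C\sum_jp_jg_j(\Phi_j+\Phi_y)\le C\eta\Phi_y+CL^{-20}.
\]
The last step uses (\ref{sse}), $\lambda\|g\|_2^2\le\Phi_y$ and $\lambda\|g\|_1\le1$. The constant $C$ is absolute, and we fix $\eta$ with $C\eta\le1/2$. The conditional mean of (\ref{incr}) is then at most $(-\Phi_y/2+CL^{-20})/m$.

For $m\ge2$, replacing $\lambda_i$ by $\lambda_{i+1}$ multiplies $\Phi_y$ by at most $1+1/(8m)$. For $m=1$ the new sum is empty. So the increment of $\Phi_y$ is at most $CL^{-20}/m$ plus $1+1/(8m)$ times the centred part of (\ref{incr}).

By (I4), $p_j\le L^{-80}$. Also $|\mathcal R_j|\le Cp_j$, and unitarity gives $\sum_j|\sum_{x\ne j}\zeta_xS_{xj}|^2\le C$. The squares of (\ref{incr}) therefore sum over $j$ to $O(L^{-80})$, and the martingale has size $L^{-40}$. Initially $\Phi_y\le L^{-2400}$, so $\Phi_y=O(L^{-19})$ throughout. The transpose is treated in the same way.

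\medskip
\emph{Proof of (I4).} The entry $S_{xy}$ is a martingale with increments $\alpha S_{xj}S_{jy}$. Let $\rho=|x-y|$. Every $j$ is at distance at least $\rho/2$ from $x$ or from $y$. Since $|z|^2\le\lambda+\psi(z)$, (I3) and (I4) give
\begin{equation}\label{var}
\sum_{j\in M\sm\{x,y\}}P_{xj}P_{jy}\le2\lambda+2L^{-10}\epsilon(\rho/2).
\end{equation}
If $\rho\le\xi L^4$, which includes the case $x=y$, the martingale has size $L^{-45}$ and (I4) follows.

If $\rho>\xi L^4$, let $i_1$ be the first index with $\theta_{i_1}<\xi L^4/\rho$. A $\xi$-chain from $x$ to $y$ has at least $k=\lceil\rho/\xi\rceil-1$ distinct intermediate sites. They cannot all be closed if $k>m_0$. Otherwise, at a time $i\le i_1$, they are all closed with probability at most $(1-\theta_i)^k\le e^{-L^3}$, because $\theta_i\ge\xi L^4/\rho-1/m_0$. Lemma \ref{range}, applied to the compression of $S^{(0)}$ to $V$, gives $|S_{xy}|\le e^{-L^2}$ up to time $i_1$. Afterwards $\lambda\le L^{-80}\epsilon(\rho)$, so by (\ref{var}) the martingale has size $L^{-5}\epsilon(\rho)^{1/2}$. This proves (I4).
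\end{proof}

\subsection{Removing a perturbation of low rank}

Closing an exceptional region is a perturbation of small rank over which we have no other control. Its effect can be spread out by closing a few more sites.

\begin{lem}\label{heal}
Let $q$ be a large integer, and let $S,W$ be unitary with $\operatorname{rank}(W-S)\le q$. Suppose that $|S_{xx}|\le1/4$ and $|S_{xy}|\le q^{-100}$ for $x\ne y$ in a finite set $V$. For $J\subset V$ put $Z=W^J-S^J$ and $w_x=\|Z|x\ra\|^2+\|Z^*|x\ra\|^2$. Starting from $J=\emptyset$, repeat the following round. Stop if $w_x\le q^{-10}$ on $V\sm J$, and otherwise add to $J$ the set $I=\{x\in V\sm J:w_x>q^{-30}\}$.

With probability at least $1-2^{-q}$ the procedure stops after at most $q$ additions. In that case, for $x,y\in V\sm J$ and $f\in\R^{V\sm J}$,
\[
|W^J_{xy}-S_{xy}|\le2q^{-5},\qquad|Q_{W^J}(f)^{1/2}-Q_S(f)^{1/2}|\le q^{-1/2}\|f\|_8 .
\]
\end{lem}

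\begin{proof}
By (\ref{res2}), $Z$ always has rank at most $q$, and $\|Z\|\le2$. So $\sum w_x\le8q$ and $|I|\le8q^{31}$, and $|J|\le8q^{32}$ during the first $q$ rounds. Then $\|1_JS1_J\|\le1/2$, and the entries of $S^J$ and $S$ on $V\sm J$ differ by $O(q^{-168})$.

Consider one round, conditionally on the past, and write $\tilde S=S^J$ and $\tilde W=W^J$. Put $R_S=a_I(1-\tilde Sa_I)^{-1}$ and $R_W=a_I(1-\tilde Wa_I)^{-1}$. Both are supported on $I\times I$, and $\|R_S\|\le2$. Moreover,
\[
R_W=R_S+R_SZR_S+R_SZR_WZR_S,\qquad R_W=\tilde W^*\big((1-\tilde Wa_I)^{-1}-1\big).
\]
The product $ZR_WZ$ involves only $q^2$ matrix elements of $R_W$. Lemma \ref{weg} thus gives $\E\|R_W\|^{1/2}\le Cq^2$, so $\|R_W\|\le Cq^4$ with probability at least $1/2$.

The new $Z$ is a compression of $Z+\tilde WR_W\tilde W-\tilde SR_S\tilde S$. For $x\in V\sm(J\cup I)$, row $x$ and column $x$ of $\tilde S$ and of $\tilde W$ have norm at most $2q^{-15}$ on $I$. With conditional probability at least $1/2$, all new weights are therefore $O(q^{-22})$ and the procedure stops. This proves the probability estimate and the bound on the entries.

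If two unitaries differ by a matrix with weights $w_x$, then (\ref{form}) and H\"older's inequality show that the square roots of their forms differ by at most $\|w\|_{4/3}^{1/2}\|f\|_8$. Here the norm is taken over $V\sm J$, and $\|w\|_{4/3}\le\|w\|_1^{3/4}\|w\|_\infty^{1/4}$. For $W^J-S^J$ this last quantity is $O(q^{-7/4})$. For $(S^J\oplus1_J)-S$ the weights are $O(q^{-168})$ with sum $O(q^{32})$, so it is $O(q^{-18})$.
\end{proof}

\subsection{Scales and good points}

Assume C$(h,\ell_0)$. From now on, constants depend only on $d$ and $h$, and $\ell_0$ is large in terms of them. At stage $k$, with $\ell=\ell_k$, we use the parameters
\begin{gather*}
L=(\log\ell)^2,\qquad\kappa=1-1/\log\ell,\qquad r=\ell^{2d+5},\qquad R=r^{200d},\qquad\xi=R^2,\\
q=R^{d+1},\qquad b=q^{3201},\qquad\xi_1=b^{d+3},\qquad\ell_{k+1}=b^{d+5}=:\ell^\gamma .
\end{gather*}
They carry the index $k$ when needed. Note that $N\le\ell$, and that $e^{-L}$ is smaller than any fixed power of $\ell$.

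We define sets $A_0\supset A_1\supset\cdots$ and good points recursively. Put $B_0(u)=\Lambda(u,R_0)\sm A_0$ and
\[
B_{k+1}(u)=\big(\Lambda(u,R_{k+1}+\xi_{(k)})\sm A_k\big)\cup\big(\Lambda(u,R_{k+1})\sm A_{k+1}\big),\qquad \xi_{(k)}=R_k^2 .
\]
Thus $\Lambda(u,R_k)\sm A_k\subset B_k(u)\subset\Lambda(u,2R_k)\sm A_k$. Let $\sigma=\sigma(d,h)\ge1$ be the constant fixed below. A point $u$ is \emph{good at stage $k$} if $H=H(B_k(u))$ and the form $Q$ of $S^{B_k(u)}$ have the following properties.
\begin{enumerate}
\item[(G1)] $|H_{xy}|\le e^{-L}$ whenever $|x-y|\ge\ell$ and one of $x,y$ lies in $\Lambda(u,R/2)$.
\item[(G2)] $|H_{xx}|\le\eta\kappa$ and $|H_{xy}|^2\le L^{-2600}$ for $x\ne y$ in $A_k\cap\Lambda(u,R/2)$.
\item[(G3)] $\|f\|_8^2\le\sigma\kappa\,Q(f)$ for $f$ supported in $A_k\cap\Lambda(u,R/2)$.
\item[(G4)] Call $\{x,y\}\subset A_k$ an \emph{edge} if $|H_{xy}|^2+|H_{yx}|^2\ge r^{-3}$. Whenever $|u'-u|\le10r$, each site of $A_k$ at $u$ is joined to $\Lambda(u',r)$ by a path of edges inside $\Lambda(u,r^2)$.
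\end{enumerate}
Otherwise $u$ is \emph{bad}.

At stage $k$, mark all sites independently, using new randomness, with probability $1/(N(2b+1)^d)$. A site is \emph{selected} if it is the only marked site within distance $b$ of itself. This has probability at least $b^{-d-1}$. We set
\[
A_{k+1}=\{x\in A_k:\ x\text{ is selected, and no point within distance }q\xi_1\text{ of }x\text{ is bad at stage }k\}.
\]

Let $\cF_k$ be generated by the coins, the marks of stages before $k$, the sets $A_0,\dots,A_k$ and the phases outside $A_k$. Three facts follow by induction. Goodness at stage $k$ is $\cF_k$-measurable. Given $\cF_k$, the phases on $A_k$ are i.i.d.\ uniform. Whether $u$ is good depends only on coins, phases and marks within distance $3R_k$ of $u$.

Define $D=D(d)$ by $\ell_k^{D}=R_{k+1}^{4d}$, and put $p_k=\sup_u\P(u\text{ is bad at stage }k)$.

\begin{thm}\label{msa}
For all $k$ we have $p_k\le\ell_k^{-D}$. Moreover, $p_k$ decays faster than any power of $\ell_k$.
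\end{thm}

The proof has three parts.

\subsubsection{The initial stage}

Outside an event of probability $\ell_0^Ce^{-L_0}\le\ell_0^{-D}$, all cubes in $\Lambda(u,R_0)$ satisfy the bounds in C$(h,\ell_0)$. Then (G1) and (G2) hold, since $H$ has range at most $s$ and $H_{xx}=0$ on $A_0$. By (\ref{cut}), the ports of one class in one cube are connected by edges. This gives (G4).

For (G3), let $\Omega\subset A_0\cap\Lambda(u,R_0/2)$ lie in one class, which has $M$ ports on each face. Call a cube \emph{full} if at most $M/2$ of its ports of that class lie outside $\Omega$. A cube that is not full and has $t$ ports in $\Omega$ contributes at least $ct^{2/3}$ to $Q(1_\Omega)$, by (\ref{cut}). If it is adjacent to a full cube, then $t\ge M/2$. If there are $F$ full cubes, the isoperimetric inequality of $\Z^d$ provides at least $cF^{2/3}$ such neighbours. Since $t\mapsto t^{2/3}$ is subadditive, $Q(1_\Omega)\ge c|\Omega|^{2/3}$.

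Only pairs within the class were used, so summing over classes gives the same bound for every $\Omega$. Now (\ref{sob}) and $\|f\|_8\le\|f\|_6$ give (G3) for a suitable $\sigma(d,h)$.

\subsubsection{Passage to a larger box}

Fix $k$ and an integer $R'$ with $\xi\le R'\le\ell^{C_1}$. Here $C_1$ is any constant, and $\ell$ is large in terms of it. We centre the box at $0$ for notation only. Put
\[
B^0=\Lambda(0,R'+\xi)\sm A_k,\qquad H^0=H(B^0),\qquad Y=A_k\cap\Lambda(0,R').
\]
Let $K$ be the set of sites of $Y$ at bad points, let $V=Y\sm K$, and let $Q^0$ be the form of $S^{B^0}$.

Let $\cE\in\cF_k$ be the event that the bad points in $\Lambda(0,2R')$ can be covered by $4\gamma$ balls of radius $6R$, and that $\|H(\Lambda\sm A_k)\|\le e^{L/2}$ for every box $\Lambda\subset\Lambda(0,2R')$. If the covering fails, there are $4\gamma$ bad points at mutual distances greater than $6R$. Independence and Lemma \ref{weg} therefore give
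\begin{equation}\label{probE}
\P(\cE^c)\le\big((5R')^dp_k\big)^{4\gamma}+\ell^Ce^{-L/4}.
\end{equation}

\begin{lem}\label{glue}
On $\cE$ the following hold, with $\Theta=r^{2d+5}$.
\begin{enumerate}
\item[\rm(i)] $|H^0_{xy}|\le e^{-L^3}$ whenever $|x-y|>\xi$ and one of $x,y$ lies in $\Lambda(0,R')$.
\item[\rm(ii)] $|H^0_{xx}|\le\eta\kappa+1/L$ and $|H^0_{xy}|^2\le L^{-2560}$ for $x\ne y$ in $V$. The paths of {\rm(G4)} starting in $V$ have steps shorter than $\ell$, and their edges satisfy $|H^0_{xy}|^2+|H^0_{yx}|^2\ge r^{-3}/2$.
\item[\rm(iii)] $\|f\|_{2d/(d-2)}^2\le\Theta^2Q^0(f)$ and $\|f\|_8^2\le\sigma(\kappa+1/L)Q^0(f)$ for $f\in\R^V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be good, with $\Lambda(u,2R)\subset\Lambda(0,R'+\xi)$. Then $B_k(u)\subset B^0$, and the difference of these sets lies outside $\Lambda(u,R)$. Identity (\ref{res1}) and (G1) have two consequences. First, the rows and columns of $H^0$ and $H(B_k(u))$ indexed by $\Lambda(u,R/2)$ differ by at most $e^{-L/3}$ in norm. This proves (ii). Second, for a site $z$ at $u$ and $|y-u|>3R$,
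\begin{equation}\label{iter}
|H^0_{zy}|\le e^{-L/2}\max_{|z'-u|\le3R}|H^0_{z'y}| .
\end{equation}

(i) By transposition we may take $x\in\Lambda(0,R')$. On $\cE$ there is an integer $\rho\le\xi/2$ such that no bad point has distance from $x$ within $4RL^3$ of $\rho$. Apply (\ref{res1}) to $\Lambda(x,\rho)\sm A_k\subset B^0$. It gives
\[
|H^0_{xy}|\le\ell^Ce^{L/2}\max_{|z-x|=\rho+1}|H^0_{zy}|.
\]
Now iterate (\ref{iter}) $\lfloor L^3\rfloor$ times, and finish with $\|H^0\|\le e^{L/2}$.

(iii) Let $\Omega\subset V$, and tile $\Z^d$ by cells of side $2r+1$. Suppose a cell meets $\Omega$ and an adjacent cell does not. By (ii), an edge of weight at least $r^{-3}/2$ leaves $\Omega$ within distance $r^2$ of the first cell. Each edge is used for at most $(Cr)^d$ pairs of cells, and $\Omega$ meets at least $|\Omega|/(N(3r)^d)$ cells. Lattice isoperimetry gives $Q^0(1_\Omega)\ge r^{-2d-4}|\Omega|^{1-1/d}$. The first inequality follows from (\ref{sob}).

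For the second we may assume $f\ge0$ and $Q^0(f)=1$. Then $\|f\|_6\le\Theta$. Write $f=\min(f,\Theta^{-4})+g$. The first term has $l^8$ norm at most $\Theta^{-1/4}$. The second has $Q^0(g)\le1$ and is supported on at most $\Theta^{30}$ sites.

Link sites of this support at distance less than $\ell$, and split $g=\sum g_i$ along the components. Each component has diameter less than $R/2$ and contains a site at a good point, so (G3) applies to $g_i$. Replacing the local forms by $Q^0$, and adding the cross terms between components, costs at most $\ell^Ce^{-L/3}$. Hence
\[
\|g\|_8^2\le\sum_i\|g_i\|_8^2\le\sigma\kappa\,Q^0(g)+\ell^Ce^{-L/3},
\]
and the claim follows.
\end{proof}

\subsubsection{The induction step}

Primes now denote the parameters of stage $k+1$, so $R'=R_{k+1}$. We show that on $\cE$ the origin is good at stage $k+1$, outside exceptional events of total probability at most $\ell^Ce^{-L/4}$. Put $B^*=B_{k+1}(0)=B^0\cup(Y\sm A_{k+1})$. The sets closed below are admissible, and there are at most $\ell^C$ of them. By Lemma \ref{weg} we may assume $\|H(B)\|\le e^{L/2}$ for each.

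\medskip
\emph{Step 1: thinning.} Let $V^1$ be the set of selected sites of $V$. Put $B^1=B^0\cup(V\sm V^1)$ and $S^1=S^{B^1}$. Given $\cF_k$ and the marks, Lemma \ref{glue} allows us to apply Proposition \ref{thin} with $A=V^1$. Distinct sites of $V^1$ are more than $b$ apart. So the off-diagonal entries of $S^1$ on $V^1$ have modulus at most $(\xi L^4/b)^{1/32}\le q^{-100}$.

\medskip
\emph{Step 2: decay.} Condition on $\cF_k$, and consider a $\xi$-chain in $Y$ of diameter $\rho\ge\xi_1/2$. It contains at least $\rho/(4b)$ sites whose projections on some axis are more than $2b$ apart. These are selected independently. At most $Cq\xi_1/b$ of them lie within distance $q\xi_1$ of a bad point. Consequently,
\begin{equation}\label{hit}
\P(\text{the chain lies in }V\sm V^1)\le e^{-L^3},\qquad\P(\text{it misses }A_{k+1})\le e^{-L^3}\ \text{ if }\rho\ge\ell'/10 .
\end{equation}
Let $T$ be the compression of $H^0$ to $Y$, which is a contraction. For $B\subset Y$,
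\[
H(B^0\cup B)=H^0+H^0a_BH^0+H^0a_BH_T(B)a_BH^0,
\]
and $H_T(B)$ is the compression of the left side to $Y$. Apply Lemma \ref{range} with $B=V\sm V^1$ and with $B=Y\sm A_{k+1}$, and use Lemma \ref{glue}(i). Whenever one of $x,y$ lies in $\Lambda(0,R')$, we obtain
\begin{equation}\label{decay}
|H(B^1)_{xy}|\le e^{-L^2/2}\ \text{ if }|x-y|\ge\xi_1,\qquad|H(B^*)_{xy}|\le e^{-L^2/2}\ \text{ if }|x-y|\ge\ell' .
\end{equation}
Since $L'=\gamma^2L$, this proves (G1).

\medskip
\emph{Step 3: closing $K$.} The unitary $W=(S^1)^K\oplus1_K$ differs from $S^1$ by an operator of rank at most $4|K|\le q$. The phases on $V^1$ are still unrevealed, so Lemma \ref{heal} applies to $S^1$, $W$ and $V^1$.

In any round, suppose $x\in V^1$ has distance at least $\xi_1$ from $K\cup J$. By (\ref{res1}) and (\ref{decay}), row $x$ and column $x$ of both $H(B^1\cup J)$ and $H(B^1\cup K\cup J)$ are within $e^{-L}$ of those of $H(B^1)$. The latter have norm at most $e^{-L}$ on $K$. Hence $w_x<q^{-30}$, and $x$ is not added to $J$.

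The final set $J$ thus lies within distance $q\xi_1$ of $K$, and so is disjoint from $A_{k+1}$. Put $S^2=S^{B^1\cup K\cup J}$ and $V^2=V^1\sm J$. On $V^2$, the entries of $S^2$ are within $2q^{-5}$ of those of $S^1$. Since $\|f\|_8^2\le\sigma Q_{S^1}(f)$, we also have $(1+1/L)Q_{S^2}\ge Q_{S^1}$ on $\R^{V^2}$.

\medskip
\emph{Step 4: second thinning.} Apply Proposition \ref{thin} to $S^2$, $V^2$ and $A=A_{k+1}\cap Y$. We use it with $L^{64}$ in place of $L$, and with $2R'$ in place of $\xi$, so that the range hypothesis is void. The other hypotheses hold by Steps 1 and 3. The resulting matrix is $S^{B^*}$.

On $A$, its off-diagonal squared moduli are at most $L^{-5120}\le(L')^{-2600}$. Its diagonal entries have modulus at most $\eta\kappa+4/L$. Its form $Q^*$ satisfies
\begin{equation}\label{trace}
(1+1/L)^3Q^*(f)\ge\min\{Q^0(g):g\in\R^V,\ g|_A=f\},\qquad f\in\R^A .
\end{equation}
Since $\kappa'-\kappa\ge L^{-1/2}/2$, properties (G2) and (G3) follow.

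\medskip
\emph{Step 5: property (G4).} Tile $\Z^d$ by cells of side $\ell'$. Let $x\in V\cap\Lambda(0,r'^2)$, and let $\mathfrak c$ be a cell adjacent to that of $x$. Concatenate paths of Lemma \ref{glue}(ii), each aimed at the centre of $\mathfrak c$, until the path meets $K$ or comes within $r$ of that centre. This path can be chosen $\cF_k$-measurably, and it stays within $2\ell'$ of the centre. If it avoids $K$, it contains a chain in $\mathfrak c$ of diameter at least $\ell'/4$. By (\ref{hit}), we may assume that every such path meets $K$ or $A\cap\mathfrak c$.

Let $x_0\in A$ be a site at the origin. Let $\Omega$ be its component in $A\cap\Lambda(0,r'^2)$ for the edges of stage $k+1$, and let $\Sigma$ be the set of cells meeting $\Omega$. Put $\chi(x)=\exp(-|x|_1/r')$, where $|x|_1$ is the $l^1$ norm of the position, and $f=\chi1_\Omega$. Then
\begin{equation}\label{upper}
Q^*(f)\le C(\ell'/r')^2\sum_{x\in\Omega}\chi(x)^2 .
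\end{equation}
To see this, note that the sum on the right is at least one. Pairs at distance at least $\ell'$ are negligible by (G1). So are the remaining pairs that leave $\Lambda(0,r'^2)$, because $\chi^2\le e^{-r'}$ there. For the other pairs inside $\Omega$ we have $|\chi(x)-\chi(y)|\le C(\ell'/r')\chi(x)$. The other pairs leaving $\Omega$ have weight less than $r'^{-3}$, and each site belongs to at most $N(3\ell')^d\le r'$ of them.

Let $g$ be the minimizer in (\ref{trace}). Suppose $x\in\Omega$ and an adjacent cell $\mathfrak c$ is not in $\Sigma$. Along the path above, $g$ goes from $\chi(x)$ to $0$. After erasing loops, the path has at most $N(5\ell')^d$ edges. By Cauchy--Schwarz it contributes at least $\ell'^{-d-1}\chi(x)^2$ to $Q^0(g)$. We take one such path for each pair of adjacent cells across the boundary of $\Sigma$. Each edge is then used a bounded number of times.

Let $\pi$ be the probability measure on cells proportional to $\chi^2$ at their centres. Let $\partial\Sigma$ be the set of cells of $\Sigma$ with a neighbour outside $\Sigma$. Combining the last estimate with (\ref{trace}) and (\ref{upper}) gives
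\[
\pi(\partial\Sigma)\le C\ell'^{\,2d+4}r'^{-2}\,\pi(\Sigma).
\]
On the other hand, $\pi$ is a product of two-sided geometric laws, whose tails are at most $Cr'/\ell'$ times their point masses. Connecting two independent samples one coordinate at a time gives $\pi(\Sigma)\pi(\Sigma^c)\le C(r'/\ell')\pi(\partial\Sigma)$. Hence
\[
\pi(\Sigma^c)\le C\ell'^{\,2d+3}/r'=C\ell'^{-2}.
\]
For $|u'|\le10r'$, the cells contained in $\Lambda(u',r')$ have measure at least $c(d)>0$. One of them therefore meets $\Omega$, which is (G4).

\medskip
If $p_k\le\ell_k^{-D}$, then $(5R')^d\le p_k^{-1/2}$. With (\ref{probE}) we obtain $p_{k+1}\le p_k^{2\gamma}+e^{-L_k/5}$. This recursion gives both statements of Theorem \ref{msa}.\qed

\subsection{Proof of Theorem \ref{main}}

For $|z|<1$ put $f_x(z)=\la x|(1-zSa_{\cX\sm\{x\}})^{-1}S|x\ra$. The argument showing that $S^B$ is a contraction gives $|f_x|\le1$. Splitting paths at their returns to $x$, as in \cite{GVWW}, gives
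\begin{equation}\label{schur}
\int\frac{1+z\zeta}{1-z\zeta}\,d\mu_x(\zeta)=\frac{1+za_xf_x(z)}{1-za_xf_x(z)}
\end{equation}
for the spectral measure $\mu_x$ of $|x\ra$.

Given the coins, $f_x(z)=\sum_\nu c_\nu z^{|\nu|}a^\nu$ with $\sum|c_\nu|^2\le1$. Let $F_x(a)=\sum c_\nu a^\nu\in L^2(\P)$. For almost every $z$ on the circle, the radial limit $f_x(z)$ equals $F_x(za)$ almost surely, and so has the law of $F_x$. Also, $F_{x,\rho}:=H(\Lambda(x,\rho)\sm\{x\})_{xx}$ is the conditional expectation of $F_x$ given the coins and the phases in $\Lambda(x,\rho)$. Thus $F_{x,\rho}\to F_x$ in $L^2$.

\medskip
\emph{Escape with positive probability.} Let $x\in A_0$ be at the point $u$. Let $\mathcal S_k$ be the event that $x$ is selected at all stages before $k$. Then $\P(\mathcal S_k)\ge(\ell_1\cdots\ell_k)^{-1}\ge\ell_k^{-2}$. Goodness at stage $i$ does not involve the marks of stages $i,i+1,\dots$. So for $i\le k$, a given point is bad at stage $i$ with probability at most $\ell_i^{2-D}$, conditionally on $\mathcal S_k$. Summing over $i\le k$ and over the points within distance $\ell_{i+1}$ of $u$, we find
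\begin{equation}\label{surv}
\P(x\in A_k\text{ and }u\text{ is good at stage }k\mid\mathcal S_k)\ge3/4 .
\end{equation}

On this event, $|H(B_k(u))_{xx}|\le\eta$ and $B_k(u)\supset\Lambda(u,b_{k-1})\sm\{x\}$. Condition on $\cF_{k-1}$, the marks and the phases on $B_k(u)$. These determine the event, and on it they determine $F_{x,b_{k-1}}$. By the mean value property, the conditional mean of $F_{x,2R_k}$ on the event is $H(B_k(u))_{xx}$.

Now $F_{x,2R_k}-F_{x,b_{k-1}}\to0$ in $L^1$, and both terms are independent of $\mathcal S_k$. Hence $\P(|F_{x,b_{k-1}}|\le1/2)\ge3/4-o(1)$, and so $\P(|F_x|\le1/2)\ge3/4$.

\medskip
\emph{Escape from every site.} Let $x\ne y$ and $S_{yx}\ne0$. Let $m(z)$ be the compression of $(1-zSa_{\cX\sm\{x,y\}})^{-1}S$ to $\{x,y\}$. It is holomorphic, contractive and independent of $a_x,a_y$. Since $m_{yx}(0)\ne0$, its radial limit has $m_{yx}(z)\ne0$ for almost every $z$ on the circle. For such $z$ we have $|m_{xx}|,|m_{yy}|<1$ and
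\[
1-|f_x(z)|^2=\la\varphi,(1-m^*m)\varphi\ra,\qquad\varphi=|x\ra+\frac{za_ym_{yx}}{1-za_ym_{yy}}\,|y\ra .
\]
If $m$ is unitary, this vanishes. If not, it vanishes for at most one value of $a_y$. The transposed argument applies to $f_y$. So, for almost every $z$, the events $|f_x(z)|<1$ and $|f_y(z)|<1$ agree almost surely.

The sites of a class are connected by such pairs, and every class meets $A_0$. Hence the event that $|f_x(z)|<1$ for all $x$ in a class has positive probability. It is translation invariant, so it has probability one. By Fubini's theorem, almost surely $|f_x(z)|<1$ for all $x$ and almost all $z$.

\medskip
\emph{Conclusion.} By (\ref{schur}), the density of $\mu_x$ is positive almost everywhere. The singular part of $\mu_x$ is carried by the set of $\zeta$ such that $f_x$ has no radial limit of modulus less than one at $\bar\zeta$. This is a Lebesgue null set that does not depend on $a_x$. By (\ref{schur}), the average of $\mu_x$ over $a_x$ is normalized Lebesgue measure. The singular part therefore vanishes almost surely.\qed

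\section{Transport}\label{s:tr}

We prove Theorem \ref{transport}. Fix a small $\eps>0$. For large $T$ choose $k$ with $\ell=\ell_k\le T^\eps<\ell_{k+1}$. We use the notation of Lemma \ref{glue} with $R'=\lceil T^2\rceil\le\ell^{3\gamma/\eps}$, and put $\Lambda=\Lambda(0,R'+\xi)$.

Let $\cE_0$ be the part of $\cE$ on which $\Lambda(0,2R')$ has no bad point. By Theorem \ref{msa} and (\ref{probE}), $\P(\cE_0^c)$ is smaller than any power of $\ell$. By (\ref{surv}), each site of $A_0$ belongs to $A_k$ with probability at least $\ell^{-2}/2$. For large $T$ we therefore have
\[
\E\big[|V|\,1_{\cE_0}\big]\ge\ell^{-3}|\Lambda| .
\]
Mark all sites anew, independently with probability $\delta=\ell^4/T$. Let $A$ be the set of marked sites of $V$, and put $B=B^0\cup(V\sm A)$ and $P'_{xy}=|S^B_{xy}|^2$. Let
\[
\rho=\big\lfloor(\eta/(\delta N\Theta^2))^{1/2}\big\rfloor\ge T^{1/2}\ell^{-C},
\]
where $C$ depends only on $d$. Call a pair $x,y$ \emph{far} if $|x-y|>\rho/(10d)$.

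\medskip
\emph{Jumps between open sites are long.} Work on $\cE_0$ and apply Proposition \ref{thin}. Let $W$ be the part of $V$ in a cube of side $\rho$, and put $\Omega=A\cap W$. By (\ref{green}) and (\ref{PG}),
\[
\la1_\Omega,P'1_\Omega\ra\le2\eta|\Omega|+2\sum_{x\ne y\in\Omega}G_{xy}.
\]
By Lemma \ref{glue}(iii) and duality, $\la1_W,G1_W\ra\le\Theta^2|W|^{1+2/d}\le N\Theta^2\rho^2|W|$. So the mean of the right side over the marks is at most $4\eta\delta|W|$.

Sum this over a tiling by cubes of side $\rho$, and average over the translates of the tiling. A pair that is not far lies in one cube for at least $9/10$ of the translates. Such pairs in $A$ thus carry expected $P'$-mass at most $5\eta\delta|V|\le\delta|V|/2$, including the exceptional event of Proposition \ref{thin}.

The columns of $P'$ indexed by $A$ have total mass $|A|$. The open sites outside $A$ that they reach lie in $\Lambda(0,R'+\xi+1)\sm\Lambda(0,R')$. There are $O(\xi|\Lambda|/T^2)$ such sites, and each receives mass at most one. Hence
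\begin{equation}\label{far}
\E\sum_{x,y\in A\text{ far}}|H(B)_{xy}|^2\ge\frac{\ell\,|\Lambda|}{3T}.
\end{equation}

\medskip
\emph{Damping at time $T$.} Put $t=e^{-1/(2T)}$ and $H_t(B)=(1-tSa_B)^{-1}S$. For $y\notin B$ let $\psi=H(B)|y\ra$ and $\psi'=H_t(B)|y\ra$. Then $\psi-\psi'=Sa_B(\psi-t\psi')$, so
\[
\|1_{B^c}(\psi-\psi')\|^2=\|1_B(\psi-t\psi')\|^2-\|1_B(\psi-\psi')\|^2\le(1-t)\|1_B\psi\|^2 .
\]
By the third bound of Lemma \ref{weg}, the expected sum of this over $y$ is at most $|\Lambda|/(2T)$. By the triangle inequality in $L^2$, the left side of (\ref{far}) is still at least $|\Lambda|/T$ when $H$ is replaced by $H_t$.

\medskip
\emph{Return to the walk.} The matrix $H_t(B)$ is the conditional expectation of $H_t(\Lambda)$ given $\cF_k$, the new marks and $a_B$. In turn, $H_t(\Lambda)$ is a conditional expectation of $H_t(\cX)=\sum_nt^n(Sa)^nS$. The terms of this series have different degrees in the phases and are therefore orthogonal. Since the new marks are independent of everything else, Jensen's inequality gives, for $x\ne y$,
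\[
\E\big[1_{\{x,y\text{ marked}\}}|H_t(B)_{xy}|^2\big]\le\delta^2\sum_{n\ge0}e^{-n/T}\,\E|\la x|U_\omega^{n+1}|y\ra|^2 .
\]
Sum over far pairs with $y\in\Lambda$ and use translation invariance. We obtain
\[
M_p(T)\ge c\,(T\delta)^{-2}\rho^p\ge c\,T^{p/2}\ell^{-8-Cp}.
\]
Since $\ell\le T^\eps$ and $\eps$ is arbitrary, the theorem follows. This completes the proof of Proposition \ref{crit}.\qed

\appendix
\section{Appendix}

We verify Condition C. In both subsections the ports of a class carry a doubly stochastic matrix $P$ from entrances to exits. Let $\Omega$ be the smaller side of a partition, and let $1_{\rm in},1_{\rm out}$ be the indicators of its entrances and exits. The left side of (\ref{cut}) is then
\begin{equation}\label{cutP}
\operatorname{cut}_P(\Omega)=\sum_{x,y}P_{xy}|1_{\rm out}(x)-1_{\rm in}(y)|=|\Omega|-2\la1_{\rm out},P1_{\rm in}\ra .
\end{equation}

\subsection{Large coins}

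Take $s=1$, $\ell_0=N$ and a single class, so that the cube matrix is the coin. In case (b), suppose $\Omega$ has $i$ entrances and $o$ exits. Splitting off the constant vector in (\ref{cutP}) gives
\[
\operatorname{cut}_P(\Omega)\ge i+o-\frac{2io}N-(1-g)\Big(i+o-\frac{i^2+o^2}N\Big)\ge g\Big(i+o-\frac{2io}N\Big)\ge\frac g2|\Omega| .
\]
In particular the ports of each cube, and hence all sites, are connected. So C$(g/2,N)$ holds for large $N$.

In case (c) all coin entries are almost surely non-zero. Two rows of the coin arise by the Gram--Schmidt procedure from independent standard complex Gaussian vectors $z,z'$. Outside an event of probability $e^{-N^c}$, all their coordinates have modulus at most $N^{1/20}$, we have $|\la z,z'\ra|\le N^{3/4}$, and each of $\sum|z_y|^2$, $\sum|z_y'|^2$, $\sum|z_yz_y'|^2$ equals $N+O(N^{3/4})$. Take a union bound over pairs of rows. Then the entries of $P$ are at most $N^{-1/2}$, and the off-diagonal entries of $PP^T$ are uniformly $(1+o(1))/N$. By the Schur test, the second singular value of $P$ is $o(1)$. The previous estimate applies with $g=1/2$.

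\subsection{Coins with $2d$ states}

Let $\mathsf J$ be the $d\times d$ matrix of ones. We use two classes, the positive and the negative directions, and start from the coin
\[
\mathsf C^\lambda=e^{i\lambda\mathsf J}\oplus e^{i\lambda\mathsf J},\qquad\lambda>0\text{ small}.
\]
The off-diagonal entries of $e^{i\lambda\mathsf J}$ have squared modulus $\mu=\lambda^2(1+o(1))$. Put $\alpha=1/(20d)$, $s=\lfloor\alpha\mu^{-1}\log(1/\lambda)\rfloor$ and $\ell_0=2ds^d$. By symmetry it is enough to treat the positive class.

Both its entrances and its exits are indexed by the $ds^{d-1}$ axis-parallel lines of the cube, which we denote by $x,y$. At each point $u$, a gate acts on the $d$ lines through $u$. It consists of $d$ independent phases followed by $e^{i\lambda\mathsf J}$. Gates at points with the same coordinate sum act on disjoint lines. Let $W_t$ be the ordered product of the gates with coordinate sum at most $t$. The full product is the cube matrix, up to entrance phases that do not change the moduli.

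Let $P_t$ be the matrix of squared moduli of $W_t$, and $\mathsf B_t$ that of layer $t$ alone. Then
\[
P_t=\mathsf B_tP_{t-1}+\sum_{u\text{ in layer }t}\mathsf N_u ,
\]
where the interference terms $\mathsf N_u$ are independent and centred given the earlier layers. The matrix $\mathsf N_u$ is supported on the rows of the lines through $u$. Let $\mathsf B$ be the product of all $\mathsf B_t$, and $\mathsf B_{>t}$ the product of those after $t$. Then $P-\mathsf B$ is the sum of the martingale differences $\mathsf B_{>t}\mathsf N_u$.

\begin{lem}\label{kin}
For small $\lambda$, $\|P-\mathsf B\|\le\lambda^{1/5}$ with probability at least $1-\exp(-\lambda^{-1/20})$.
\end{lem}

\begin{proof}
Write $W=W_{t-1}$ and $F=\operatorname{diag}f$. With $x,x'$ denoting lines through $u$, expanding the squared moduli gives
\[
\|\mathsf N_uf\|^2\le C\lambda^2\sum_{x\ne x'}|(WFW^*)_{xx'}|^2,\qquad\sum_y|(\mathsf N_u)_{xy}|^2\le C\lambda^2\sum_{x'\ne x}\sum_y|W_{xy}W_{x'y}|^2+C\lambda^4 .
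\]
In particular $\|\mathsf N_u\|\le C\lambda$.

Group the layers into windows of length $\lceil\lambda^{-1/2}\rceil$, and let $W_0$ be the matrix at the start of a window. Throughout the window, $W=D(1+E)W_0$ with $D$ diagonal unitary and $\|E\|\le C\lambda^{1/2}$. The key fact is that two lines cross at most once.

Sum the first bound over the window. With $W_0$ in place of $W$, the total is at most $C\lambda^2\|W_0FW_0^*\|_{\rm HS}^2=C\lambda^2\|f\|_2^2$. Each layer adds an error of at most $C\lambda^3\|f\|_2^2$.

Next fix $x$ and sum the second bound over the points of $x$ in the window. With $W_0$ in place of $W$, the total is at most $C\lambda^2$, since the lines $x'$ are distinct. Each layer adds an error of at most $C\lambda^{5/2}$, since a row of $P_t$ moves by $O(\lambda^{1/2})$ in $l^1$. The matrix $\mathsf N_u\mathsf N_u^*$ is at most $d$ times its diagonal, and $\mathsf B_{>t}$ varies by $O(\lambda^{3/2})$ in norm within a window.

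Each window therefore contributes $O(\lambda^2)$ to both variances in (\ref{freed}). There are $O(\lambda^{-3/2}\log(1/\lambda))$ windows. Apply (\ref{freed}) with $b=C\lambda$ and $v=C\lambda^{1/2}\log(1/\lambda)$.
\end{proof}

The matrix $\mathsf B$ is the exit distribution of a classical directed walk, which turns into each other direction with probability $\mu$ at every step. Once this walk leaves a line it never meets it again. Hence
\[
\lambda^{d\alpha}\le\mathsf B_{xx}=(1-(d-1)\mu)^s\le\lambda^\alpha,\qquad\mathsf B_{xy}\le\mu\ \text{ for }x\ne y .
\]
If $x$ and $y$ cross, the path with one turn gives $\mathsf B_{xy}\ge\lambda^{2d\alpha}/s$.

Join two uniformly chosen lines by picking a uniform point on each and changing one coordinate at a time. This uses at most $d+1$ crossings, each at a uniformly distributed point. So any partition of the lines whose smaller part has $n$ elements separates at least $csn$ crossing pairs. We apply this to $1_{\rm in}$, and use the diagonal of $\mathsf B$ to control $\|1_{\rm in}-1_{\rm out}\|_1$. Then (\ref{cutP}) gives
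\[
\operatorname{cut}_{\mathsf B}(\Omega)\ge c\lambda^{2d\alpha}|\Omega|=c\lambda^{1/10}|\Omega| .
\]

On the event of Lemma \ref{kin}, $\operatorname{cut}_P(\Omega)\ge\operatorname{cut}_{\mathsf B}(\Omega)-\lambda^{1/5}|\Omega|$. If $|\Omega|\ge\lambda^{-1/2}$, this is at least $|\Omega|^{2/3}$. If $|\Omega|<\lambda^{-1/2}$, the upper bounds on $\mathsf B$ give
\[
\operatorname{cut}_P(\Omega)\ge(1-\lambda^\alpha-\mu|\Omega|-\lambda^{1/5})|\Omega|\ge|\Omega|/2 .
\]
So (\ref{cut}) holds with $h=1/2$, and all entries of $P$ are at most $2\lambda^\alpha$.

Finally, fix $\lambda$ so small that $\ell_0\ge\ell_*(d,1/4)$, $3\lambda^\alpha\le(\log\ell_0)^{-5200}$ and $2\exp(-\lambda^{-1/20})\le e^{-(\log\ell_0)^2}$. For the coin $\mathsf C^\lambda$, the walk restricted to the closed sites of a cube is nilpotent. The cube matrix is therefore continuous in the coin at $\mathsf C^\lambda$, uniformly in the phases. So C$(1/4,\ell_0)$ holds on a neighbourhood of $\mathsf C^\lambda$ in $U(2d)$. We take this neighbourhood so small that the coin entries within each class stay non-zero, which connects the sites of each class. We let $\mathcal O$ be the union of these neighbourhoods over all sufficiently small $\lambda$. This completes the proofs of Theorems \ref{main} and \ref{transport}.\qed

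\end{document}
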